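\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=27mm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\WD}{\mathit{WD}}
\newcommand{\bs}{\backslash}
\newcommand{\ep}{\varepsilon}
\newcommand{\pair}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
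\numberwithin{equation}{section}

\title{On the Plancherel decomposition of $\Sp(2n)\bs\U(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Sakellaridis--Venkatesh conjecture on the $L^2$-spectrum for the spherical varieties $\Sp(2n)\bs\U(2n)$ and $\Sp(2n)\bs\U(2n+1)$ over a $p$-adic field. The second variety is not wavefront. Its spectrum consists of generic endoscopic representations, whose multiplicities count decompositions of the $L$-parameter.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, let $G$ be a quasi-split reductive group over $F$, and let $X=H\bs G$ be a spherical variety with $H$ reductive. Then $G(F)$ acts unitarily on $L^2(X(F))$. One attaches to $X$ an $L$-group ${}^LG_X$ and a homomorphism
\[
{}^LG_X\times\SL_2(\C)\rightarrow{}^LG
\]
(see \cite{SV}, \cite{KS}). A tempered $L$-parameter $\phi$ with values in ${}^LG_X$ therefore gives an $A$-parameter of $G$, and so an $A$-packet. Sakellaridis and Venkatesh predicted that these packets describe the spectrum of $X$.

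\begin{conj}\label{SVconj}
There is a decomposition
\[
L^2(X(F))\cong\int^\oplus\HH_\phi\,d\phi
\]
over the tempered $L$-parameters with values in ${}^LG_X$. Here $d\phi$ is in the Lebesgue class, and almost every $\HH_\phi$ is a multiplicity-free (possibly empty) sum of members of the $A$-packet attached to $\phi$.
\end{conj}

This is \cite[Conjecture 16.2.2]{SV} when $G$ is split. For a quasi-split group one uses the Galois form of the dual group of $X$.

When $G$ is split and $X$ is wavefront, Sakellaridis and Venkatesh reduced the decomposition of $L^2(X(F))$, under some hypotheses, to the discrete spectra of the boundary degenerations of $X$. Delorme \cite{De2} did this for symmetric spaces. These theorems do not identify the discrete spectra, and Conjecture \ref{SVconj} has been approached one family at a time. Gan and Gomez \cite{GG} treated many varieties of small rank by the theta correspondence. In arbitrary rank, Beuzart-Plessis \cite{BP} treated $\GL_n(F)\bs\GL_n(E)$ for a quadratic extension $E/F$, and Lapid and Offen \cite{LO} treated $\Sp_{2n}(F)\bs\GL_{2n}(F)$.

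We prove Conjecture \ref{SVconj} for the two varieties which come from the inclusions
\[
\Sp(2n)\subset\U(2n)\subset\U(2n+1),
\]
where the unitary groups are quasi-split and attached to $E/F$. The variety $\Sp(2n)\bs\U(2n)$ is symmetric. Its dual group is $\GL_n(\C)$, and the map to the dual group of $\U(2n)$ is the tensor product with the standard representation $S_2$ of $\SL_2(\C)$. The variety $\Sp(2n)\bs\U(2n+1)$ is neither symmetric nor wavefront. Its $L$-group is that of the endoscopic group $\U(n)\times\U(n+1)$, and $\SL_2(\C)$ acts trivially.

Let $\Phi_m$ be the set of $m$-dimensional tempered conjugate-orthogonal representations of the Weil--Deligne group of $E$. It is the set of tempered $L$-parameters of $\U(m)$, up to a twist by a character when $m$ is even. For $\phi\in\Phi_{2n+1}$, let $\pi(\phi)$ be the generic member of the $L$-packet of $\phi$. Our main result is the following.

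\begin{thm}\label{odd}
For every $n\geq1$, we have
\[
L^2(\Sp(2n)\bs\U(2n+1))\cong\int^\oplus_{\Phi_n\times\Phi_{n+1}}\pi(\phi_1\oplus\phi_2)\,d\phi_1\,d\phi_2.
\]
\end{thm}

For $\phi_1\in\Phi_n$, let $\tau(\phi_1)$ be the corresponding tempered representation of $\GL_n(E)$. Let $J(\phi_1)$ be the Langlands quotient of the representation of $\U(2n)$ induced from $\tau(\phi_1)|\det|_E^{1/2}$. It belongs to the $A$-packet of $\phi_1\boxtimes S_2$.

\begin{thm}\label{even}
For every $n\geq1$, we have
\[
L^2(\Sp(2n)\bs\U(2n))\cong\int^\oplus_{\Phi_n}J(\phi_1)\,d\phi_1.
\]
\end{thm}

The map $(\phi_1,\phi_2)\mapsto\phi_1\oplus\phi_2$ is not injective, and its fibers appear as multiplicities.

\begin{cor}\label{mult}
Let $\pi$ be an irreducible unitary representation of $\U(2n+1)$.
\begin{enumerate}
\item The multiplicity of $\pi$ as a subrepresentation of $L^2(\Sp(2n)\bs\U(2n+1))$ is the number of pairs of discrete parameters $(\phi_1,\phi_2)\in\Phi_n\times\Phi_{n+1}$ with $\pi\cong\pi(\phi_1\oplus\phi_2)$.
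\item Suppose that $\pi$ is supercuspidal with $L$-parameter $\phi$. If $\pi$ is generic, then $\dim\Hom_{\Sp(2n)}(\pi,\C)$ is the number of $n$-dimensional subrepresentations of $\phi$. Otherwise it is zero.
\end{enumerate}
\end{cor}

For $n=1$, the relation between these periods, genericity and endoscopy was found by Gelbart, Rogawski and Soudry \cite{GRS}, and the variety is a quadric to which the method of \cite{GG} applies. Symplectic periods on $\U(2n)$ were studied by Dijols and Prasad \cite{DP}, who predicted the shape of the $A$-parameters which occur, and by Mitra and Offen \cite{MO}. We know of no earlier determination of either spectrum for general $n$.

The proof has two steps. First, we unfold the $L^2$-norm on $\Sp(2n)\bs\U(2n)$ to a weighted norm of a degenerate Whittaker function, in the manner of \cite[\S 9.5]{SV}. This function factors through the Siegel Levi subgroup, and Theorem \ref{even} is then deduced from the Plancherel formula of Beuzart-Plessis. Second, we induce $J(\phi_1)$ to the larger group $\U(2n+1)$. The inner product on $J(\phi_1)$ is given by an intertwining operator at $s=1/2$. For $0<s<1/2$, we transport this operator to the Whittaker space of $\U(2n+1)$, where it becomes multiplication by a ratio of $\gamma$-factors. As $s$ tends to $1/2$, the resulting measure concentrates on the parameters which contain $\phi_1$. We learned this use of a spectral limit from \cite{BP}.

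We do not compute the relative characters, and we determine $\Hom_{\Sp(2n)}(\pi,\C)$ only for supercuspidal $\pi$. The archimedean case is not treated. The known results on which we rely are stated in \S\ref{known}.

\subsection*{Notations}
We identify an algebraic group with its group of $F$-points. The conjugation of $E/F$ is $x\mapsto\bar x$, and $|\cdot|$ is the normalized absolute value of $E$. We fix non-trivial characters $\psi_F$ of $F$ and $\psi_E$ of $E/F$. Induction is normalized, and inner products are linear in the first variable. The smooth vectors of a unitary representation $\HH$ are denoted by $\HH^\infty$. Haar measures are fixed, and positive constants which depend only on them are omitted.

\section{Tempered representations of unitary groups}\label{known}
Here we fix the groups and collect the results from the literature which the proofs require.

\subsection{Groups and generic characters}
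Let $W$ be a symplectic space over $F$ with a symplectic basis $e_1,\dots,e_n,f_n,\dots,f_1$. Choose $\iota\in E^\times$ with $\bar\iota=-\iota$. We equip $V'=W\otimes_FE$ with the hermitian form $\iota\pair{x,\bar y}$, and let $V$ be the orthogonal sum of $V'$ and an anisotropic line $Ee_0$. Put
\[
H=\Sp(W)\subset G'=\U(V')\subset G=\U(V).
\]
Since $H^1(F,H)$ is trivial, $H\bs G'$ and $H\bs G$ are the sets of $F$-points of our two varieties.

Let $A$ be the $E$-span of $e_1,\dots,e_n$, and let $P=MU$ be its stabilizer in $G'$. We identify $M$ with $\GL(A)=\GL_n(E)$, so that $\delta_P(m)=|\det m|^n$. Put $M_F=M\cap H=\GL_n(F)$. Let $U_G$ be the unipotent radical of the stabilizer of $A$ in $G$. The map $u\mapsto x(u)=ue_0-e_0$ identifies $U_G/U$ with $A$.

Let $N_M\subset M$ be the upper triangular unipotent subgroup, and put $N'=N_MU$ and $N=N_MU_G$. We define a generic character of $N$ by
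\[
\psi(vu)=\psi_E(v_{1,2}+\dots+v_{n-1,n}+x(u)_n),\qquad v\in N_M,\ u\in U_G.
\]
It is trivial on $U$ and on $N'\cap H$. All generic characters of $N$ are conjugate to $\psi$.

\subsection{$L$-parameters and local factors}\label{param}
A representation $\alpha$ of $\WD_E=W_E\times\SL_2(\C)$ is tempered if $\alpha(W_E)$ is bounded. We write $\alpha^*={}^c\alpha^\vee$ for its conjugate dual. For conjugate-orthogonal and conjugate-symplectic representations, and for the Asai representations $\As^\pm$, see \cite[\S 3, \S 7]{GGP}.

Every element of $\Phi_m$ lies in a family
\begin{equation}\label{family}
\phi_x=\phi_0\oplus\bigoplus_{i=1}^k\left(\delta_i|\cdot|^{\sqrt{-1}x_i}\oplus\delta_i^*|\cdot|^{-\sqrt{-1}x_i}\right).
\end{equation}
Here $\phi_0$ is a multiplicity-free sum of irreducible conjugate-orthogonal representations, the $\delta_i$ are irreducible and tempered, and $x$ runs over a compact torus $\T$, which is a quotient of $\R^k$ by a lattice. The parameter is discrete if $k=0$. The set $\Phi_m$ is a disjoint union of the images of countably many such tori. We let $d\phi$ be the sum of the images of their Haar measures. Almost every $\phi$ is multiplicity-free.

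We use the following standard facts about $L$-factors of tempered representations. They have no zeros, and they have no poles for $\mathrm{Re}(z)>0$. If $\alpha$ and $\beta$ are irreducible, then $L(z,\alpha\otimes\beta^\vee)$ has a pole at $z=0$ exactly when $\alpha\cong\beta$. Likewise $L(z,\As^+(\alpha))$ (resp.~$L(z,\As^-(\alpha))$) has a pole at $z=0$ exactly when $\alpha$ is conjugate-orthogonal (resp.~conjugate-symplectic). These poles are simple. Finally, for arbitrary $\alpha$ and $\beta$,
\begin{equation}\label{asai}
\As^\pm(\alpha\oplus\beta)\cong\As^\pm(\alpha)\oplus\As^\pm(\beta)\oplus\Ind_{\WD_E}^{\WD_F}(\alpha\otimes{}^c\beta).
\end{equation}

\subsection{Local Langlands correspondence and Plancherel formulas}\label{LLC}
We use the local Langlands correspondence of Mok \cite{Mo}; for its prerequisites, see \cite{AGIKMS} and \cite{HD}. It partitions the tempered dual of $G$ into $L$-packets indexed by $\Phi_{2n+1}$. Each packet has a generic member by \cite[Corollary 9.2.4]{Mo}, and only one by \cite[Theorem 3.1]{At}. This defines $\pi(\phi)$.

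For a family \eqref{family} in $\Phi_{2n+1}$, let $\pi_x$ be the representation of $G$ parabolically induced from the discrete series attached to the $\delta_i|\cdot|^{\sqrt{-1}x_i}$ and from $\pi(\phi_0)$. It is a direct sum of members of the packet of $\phi_x$. By Rodier's theorem \cite{Ro}, it contains $\pi(\phi_x)$ exactly once. We realize all $\pi_x$ on one space by the compact picture.

Let $\pi$ be $\pi(\phi)$ or $\pi_x$, and let $K\subset G$ be a compact open subgroup. By \cite[Proposition 2.3]{LM}, there is a non-zero Whittaker functional $\lambda$ on $\pi$, unique up to a scalar of absolute value one, such that
\begin{equation}\label{stable}
\int_{N_0}(\pi(u)v,v')\psi(u)^{-1}du=\lambda(v)\overline{\lambda(v')},\qquad v,v'\in\pi^K.
\end{equation}
Here $N_0$ is any compact open subgroup of $N$ which is sufficiently large in terms of $K$ alone. In particular, the right hand side is continuous in $x$ when $\pi=\pi_x$. Put $W_v(g)=\lambda(\pi(g)v)$.

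For $\xi\in C_c^\infty(N\bs G,\psi)$, define $\widehat\xi(\phi)\in\pi(\phi)$ by
\begin{equation}\label{fourier}
(\widehat\xi(\phi),v)=\int_{N\bs G}\xi(g)\overline{W_v(g)}\,dg.
\end{equation}
The same definition for $\pi_x$ gives a vector in the summand $\pi(\phi_x)$, since $\lambda$ vanishes on the other summands. Hence $\|\widehat\xi(\phi_x)\|^2$ is continuous in $x$. If $\xi$ is $K$-invariant, this function vanishes outside finitely many tori, which depend only on $K$.

\begin{thm}\label{whittaker}
For $\xi,\xi'\in C_c^\infty(N\bs G,\psi)$, we have
\[
(\xi,\xi')=\int_{\Phi_{2n+1}}(\widehat\xi(\phi),\widehat{\xi'}(\phi))\,d\mu(\phi).
\]
On a torus $\T$ of dimension $k$, the measure $\mu$ is a positive multiple of $|\gamma^*(\phi_x)|\,dx$, where
\[
\gamma^*(\phi_x)=\lim_{z\to0}\zeta_F(z)^k\gamma(z,\As^-(\phi_x),\psi_F).
\]
\end{thm}

The first assertion is the Whittaker--Plancherel formula (\cite{De1}, \cite[\S 6.3]{SV}). It follows from Harish-Chandra's Plancherel formula and \eqref{stable}. The second is the formula for the Plancherel density of a unitary group proved in \cite[\S 5]{BP}. Note that $\As^-$ is the adjoint representation for $\U(2n+1)$. We also need the main theorem of \cite{BP}.

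\begin{thm}\label{galois}
As representations of $M=\GL_n(E)$,
\[
L^2(M_F\bs M)\cong\int^\oplus_{\Phi_n}\tau(\phi_1)\,d\phi_1.
\]
\end{thm}

We record a standard estimate. Let $t=\mathrm{diag}(t_1,\dots,t_n)\in M$, and let $\delta_M(t)$ be the modulus of $t$ on $N_M$. Let $v$ be a $K$-invariant unit vector in $\pi_x$, and let $g$ lie in a compact set. Then $W_v(tg)$ vanishes unless $|t_1|\ll\dots\ll|t_n|\ll1$, and
\begin{equation}\label{bound}
|W_v(tg)|\ll\delta_M(t)^{1/2}|\det t|^{(n+1)/2}\Bigl(1+\sum_i\bigl|\log|t_i|\bigr|\Bigr)^d
\end{equation}
for some $d$, uniformly in $x\in\T$. To see the uniformity, shrink $K$ and translate $t$ by a fixed element. We may then assume that $g=1$, that $t$ contracts $N$, that $K$ has an Iwahori factorization, and that $\psi$ is trivial on $K\cap N$. In this situation $W_v(t)$ is the matrix coefficient of $v$ against the vector which represents $\lambda$ on $\pi_x^K$. This vector is bounded in $x$ by \eqref{stable}, so Harish-Chandra's bound for tempered matrix coefficients applies. In the same way, a Whittaker function of a tempered representation of $M$ is bounded by $\delta_M(t)^{1/2}$ times a power of the logarithm, and vanishes unless $|t_1|\ll\dots\ll|t_n|$.

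\subsection{Zeta integrals and intertwining operators}\label{zeta}
Let $\phi_1\in\Phi_n$ and $\tau=\tau(\phi_1)$. Let $P_n\subset M$ be the subgroup of matrices with last row $(0,\dots,0,1)$. By \cite{Be1}, we can normalize the Whittaker functional $\ell$ on $\tau$ so that
\begin{equation}\label{kirillov}
(y,y')=\int_{N_M\bs P_n}\ell(\tau(p)y)\overline{\ell(\tau(p)y')}\,dp.
\end{equation}
For real $s$, put $I(\phi_1,s)=\Ind_P^{G'}(\tau|\det|^s)$. Let $\pair{\,,\,}$ be the invariant sesquilinear pairing between $I(\phi_1,-s)$ and $I(\phi_1,s)$.

Since $\phi_1^*\cong\phi_1$, the standard intertwining operator, followed by a fixed isomorphism of the inducing data, is a map
\[
M(s)\colon I(\phi_1,s)\rightarrow I(\phi_1,-s).
\]
It depends continuously on $s>0$. By the Langlands classification, $J(\phi_1)$ is the unique irreducible quotient of $I(\phi_1,1/2)$, the unique irreducible subrepresentation of $I(\phi_1,-1/2)$, and the image of $M(1/2)$.

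For $h\in I(\phi_1,s)$ and $v\in\pi(\phi)$, consider the Rankin--Selberg integral
\[
Z(h,v)=\int_{N'\bs G'}\ell(h(g))\overline{W_v(g)}\,dg.
\]
By \eqref{bound} and the Iwasawa decomposition, it is majorized by the integral of $|\det t|^{s+1/2}$ times a power of the logarithm over $|t_1|\ll\dots\ll|t_n|\ll1$. Thus it converges absolutely for $s>-1/2$, locally uniformly in $s$ and uniformly on each torus of parameters.

\begin{thm}\label{FE}
For $0<s<1/2$, we have $Z(M(s)h,v)=c(s,\phi)Z(h,v)$ with
\[
c(s,\phi)=a\,b^s\,\frac{\gamma(s+\frac12,\phi^\vee\otimes\phi_1,\psi_E)}{\gamma(2s,\As^+(\phi_1),\psi_F)}.
\]
Here $b>0$ is independent of $\phi$, and $a\in\C^\times$ depends only on $\phi_1$ and the central character of $\pi(\phi)$.
\end{thm}

This is the local functional equation of the integrals of Ben-Artzi and Soudry \cite{BAS}. The identification of the numerator with the factor of the $L$-parameter is due to Cheng and Wang \cite{CW}. In these papers $M(s)$ is normalized by Shahidi's local coefficient, which equals the denominator up to a factor of the form $ab^s$ (\cite{Sh}, \cite{He}).

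\section{Proof of Theorem \ref{even}}
Let $\HH$ be a unitary representation of a reductive $p$-adic group $L$. We call a linear form $w$ on $\HH^\infty$ \emph{faithful} if it has the following two properties.
\begin{itemize}
\item It is continuous on $\HH^K$ for every compact open subgroup $K$.
\item If $v\in\HH^\infty$ and $w(gv)=0$ for all $g\in L$, then $v=0$.
\end{itemize}
We will construct faithful forms on $L^2(H\bs G')$ and $L^2(M_F\bs M)$, and compare their spectral expansions.

\subsection{Unfolding}
Let $(L,L_F,N_L,W_L)$ be either $(G',H,N',W)$ or $(M,M_F,N_M,A\cap W)$. In both cases $L$ acts on $W_L\otimes_FE$, and $\det$ refers to this action. For $f\in C_c^\infty(L_F\bs L)$, put
\[
w_L(f)=\int_{(N_L\cap L_F)\bs N_L}f(u)\psi(u)^{-1}du.
\]
The integrand has compact support, because the orbits of a unipotent group on an affine variety are closed.

\begin{lem}\label{unfold}
The form $w_L$ extends to a faithful form on $L^2(L_F\bs L)^\infty$.
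\end{lem}

\begin{proof}
Let $\Lambda$ be a lattice in $W_L\otimes_FE$ over the ring of integers $\mathcal{O}_E$, with characteristic function $1_\Lambda$. Put
\[
v_\Lambda(g)=|\det g|^{-1/2}\,\vol(W_L\cap g\Lambda).
\]
This is a positive function on $L_F\bs L$. It is bounded, since the $\mathcal{O}_E$-span of $W_L\cap g\Lambda$ lies in $g\Lambda$, and so $\vol(W_L\cap g\Lambda)^2\ll|\det g|$. We claim that
\begin{equation}\label{identity}
\int_{N_L\bs L}|w_L(gf)|^2\,1_\Lambda(g^{-1}e_1)\,|\det g|^{-1/2}dg=\int_{L_F\bs L}|f(g)|^2v_\Lambda(g)\,dg,
\end{equation}
where $gf$ is the right translate of $f$.

Let $W_k\subset W_L$ be spanned by the basis vectors with index greater than $k$. Let $D_k\subset L_F$ be $\Sp(W_k)$ in the first case and $\GL(W_k)$ in the second. Let $N_k$ be the unipotent radical of the stabilizer in $L$ of the flag defined by $e_1,\dots,e_k$, with $N_0=1$. For $1\leq k\leq n$, put
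\[
Q_k=\Stab_{D_{k-1}}(e_k)\ltimes N_{k-1}.
\]
Let $\psi_k$ be the character of $Q_k$ which is trivial on the first factor and equals $\psi$ on $N_{k-1}$. Then $Q_1=\Stab_{L_F}(e_1)$ and $(Q_n,\psi_n)=(N_L,\psi)$. Define
\[
F_1(g)=f(g)1_\Lambda(g^{-1}e_1)|\det g|^{-1/4},\qquad
F_k(g)=\int_{(N_{k-1}\cap L_F)\bs N_{k-1}}F_1(ug)\psi(u)^{-1}du.
\]
The modulus character of $Q_1$ is $|\det|^{-1/2}$, so $F_1$ lies in the unitary induction $\Ind_{Q_1}^L\psi_1$. Since $Q_1\bs L_F\cong W_L\setminus\{0\}$, the right hand side of \eqref{identity} is $\|F_1\|^2$. Since $N_L$ fixes $e_1$, the left hand side is $\|F_n\|^2$.

For $k<n$, put $B_k=(N_k\cap L_F)N_{k-1}$, so that $Q_k=D_k\ltimes B_k$. The group $B_k$ is normal in $N_k$. Taking the coefficient of $e_k$ in $uy$, for $u\in N_k$ and $y\in W_k$, gives
\[
A_k:=N_k/B_k\cong\Hom_F(W_k,E/F).
\]
Thus the Pontryagin dual of $A_k$ is $W_k$, and $D_k$ acts transitively on its non-zero elements. The character $\psi_k$ extends to $D_k\ltimes N_k$ by $u\mapsto\psi_E(u_{1,2}+\dots+u_{k-1,k})$. On $N_k$, the character $\psi_{k+1}$ is the product of this extension and the character of $A_k$ given by $e_{k+1}\in W_k$. The stabilizer of the latter in $D_k\ltimes N_k$ is $Q_{k+1}$.

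Consequently the Fourier transform on $A_k$ gives an isometry
\[
\Ind_{Q_k}^{D_k\ltimes N_k}\psi_k\cong\Ind_{Q_{k+1}}^{D_k\ltimes N_k}\psi_{k+1}.
\]
For each $g$, the function $u\mapsto F_k(ug)$ on $N_k$ has compact support modulo $B_k$, and
\[
F_{k+1}(g)=\int_{B_k\bs N_k}F_k(ug)\psi(u)^{-1}du.
\]
So the isometry carries $F_k$ to $F_{k+1}$, and induction in stages gives $\|F_k\|=\|F_{k+1}\|$. This proves \eqref{identity}.

Now let $f$ be $K$-invariant, and choose $\Lambda\supset Ke_1$. Restricting the left hand side of \eqref{identity} to $N_LK$, we get $|w_L(f)|\ll_K\|f\|$. Hence $w_L$ extends to $L^2(L_F\bs L)^\infty$, continuously on each space of $K$-invariant vectors. If $f_j\to f$ in such a space with $f_j$ compactly supported, then the functions $g\mapsto w_L(gf_j)$ converge pointwise. By \eqref{identity} they also converge in the weighted $L^2$-space. So \eqref{identity} holds for $f$. As $v_\Lambda$ is positive, the extension is faithful.
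\end{proof}

\subsection{Spectral expansion of a faithful form}
The next lemma is a simple case of the method of \cite{Be2}.

\begin{lem}\label{expand}
Let $\HH=\int^\oplus\HH_t\,d\nu(t)$ be a decomposition of a separable unitary representation of $L$, and let $w$ be a faithful form on $\HH^\infty$. Then there are forms $w_t$ on $\HH_t^\infty$, faithful for almost all $t$, such that
\[
w(v)=\int w_t(v_t)\,d\nu(t),\qquad v\in\HH^\infty.
\]
The integral converges absolutely.
\end{lem}

\begin{proof}
Take a decreasing basis $K_j$ of compact open subgroups. On $\HH^{K_j}$, the form $w$ is the inner product with a vector $\xi^j\in\HH^{K_j}$. The $K_j$-average of $\xi^{j+1}$ is $\xi^j$. The same relations hold between the $\xi_t^j$ for almost all $t$, so these vectors define $w_t$. The second condition of faithfulness says that the translates of the $\xi^j$ span a dense subspace. These translates form a countable set, so their components span a dense subspace of almost every $\HH_t$.
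\end{proof}

Apply this to $w_M$ and the decomposition in Theorem \ref{galois}. The space $C_c^\infty(M_F\bs M)$ has countable dimension, and its vectors have countable orbits. So for almost all $\phi_1$ we obtain a surjective $M$-map $f\mapsto f_{\phi_1}$ onto $\tau(\phi_1)^\infty$, and a non-zero form $\ell_{\phi_1}$ on $\tau(\phi_1)^\infty$, such that
\begin{equation}\label{wM}
w_M(f)=\int_{\Phi_n}\ell_{\phi_1}(f_{\phi_1})\,d\phi_1.
\end{equation}

\subsection{Proof}
Put $\mathcal{S}=C_c^\infty(H\bs G')$. For $f\in\mathcal{S}$, $g\in G'$ and $m\in M$, define
\[
Rf(g)(m)=|\det m|^{-(n-1)/2}\int_{(U\cap H)\bs U}f(umg)\,du.
\]
An element $m\in M_F$ acts on $U/(U\cap H)\cong\wedge^2F^n$ with modulus $|\det m|^{(n-1)/2}$. Hence $Rf(g)$ is a function on $M_F\bs M$. Since $P\cap H$ is parabolic in $H$, the $P$-orbit of the base point of $H\bs G'$ is closed. It follows that $Rf(g)$ has compact support, and that $f\mapsto Rf(1)$ maps $\mathcal{S}$ onto $C_c^\infty(M_F\bs M)$. As $|\det|^{(n-1)/2}=\delta_P^{1/2}|\det|^{-1/2}$, the formula $R_{\phi_1}f(g)=(Rf(g))_{\phi_1}$ defines a non-zero $G'$-map
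\[
R_{\phi_1}\colon\mathcal{S}\rightarrow I(\phi_1,-1/2)
\]
for almost all $\phi_1$. We have $w_{G'}(f)=w_M(Rf(1))$. By \eqref{wM}, therefore,
\begin{equation}\label{wG}
w_{G'}(f)=\int_{\Phi_n}\ell_{\phi_1}(R_{\phi_1}f(1))\,d\phi_1.
\end{equation}

Let $\mathcal{Z}$ be the Bernstein center of $G'$. Let $\Omega$ be the set of hermitian points of its spectrum, that is, of cuspidal supports which are fixed by the hermitian dual. The algebra of functions on $\Omega$ given by $\mathcal{Z}$ separates points and is stable under complex conjugation.

The cuspidal support $\omega(\phi_1)$ of $I(\phi_1,-1/2)$ lies in $\Omega$, because it is also that of the hermitian dual $I(\phi_1,1/2)$. The map $\phi_1\mapsto\omega(\phi_1)$ is injective. Indeed, $\omega(\phi_1)$ determines the sum of the cuspidal supports of $\tau(\phi_1)|\det|^{1/2}$ and $\tau(\phi_1)|\det|^{-1/2}$. This sum determines the cuspidal support of $\tau(\phi_1)$, and a tempered representation of $\GL_n(E)$ is determined by its cuspidal support.

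Decompose $L^2(H\bs G')=\int_\Omega^\oplus\HH_\omega\,d\nu(\omega)$ under $\mathcal{Z}$, with $\HH_\omega\neq0$. For almost all $\omega$, we have a $G'$-map $f\mapsto f_\omega$ from $\mathcal{S}$ to $\HH_\omega^\infty$ with dense image. Let $w_\omega$ be the faithful forms obtained from $w_{G'}$ by Lemmas \ref{unfold} and \ref{expand}. Applying \eqref{wG} to $zf$ with $z\in\mathcal{Z}$, we find
\[
\int_\Omega z(\omega)\,w_\omega(f_\omega)\,d\nu(\omega)=\int_{\Phi_n}z(\omega(\phi_1))\,\ell_{\phi_1}(R_{\phi_1}f(1))\,d\phi_1.
\]
For fixed $f$, both sides are integrals of $z$ against finite complex measures with compact support in $\Omega$. By the Stone--Weierstrass theorem, these two measures are equal.

Now let $f$ run over a countable basis of $\mathcal{S}$. For $\nu$-almost all $\omega$, some $w_\omega(f_\omega)$ is non-zero. For almost all $\phi_1$, some $\ell_{\phi_1}(R_{\phi_1}f(1))$ is non-zero. Hence $\nu$ is equivalent to the image of $d\phi_1$, and we may take it to be this image. Then, for almost all $\phi_1$ and for $\omega=\omega(\phi_1)$,
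\[
w_\omega(f_\omega)=\ell_{\phi_1}(R_{\phi_1}f(1))\qquad\text{for all }f\in\mathcal{S}.
\]

We apply this identity to all translates of $f$. Since $w_\omega$ is faithful, the left hand side vanishes for all of them if and only if $f_\omega=0$. Since $\tau(\phi_1)$ is irreducible and $\ell_{\phi_1}\neq0$, the right hand side vanishes for all of them if and only if $R_{\phi_1}f=0$. Therefore $\HH_\omega$ is the completion of $R_{\phi_1}(\mathcal{S})$ for an invariant inner product.

So $R_{\phi_1}(\mathcal{S})$ is a non-zero unitarizable subrepresentation of $I(\phi_1,-1/2)$. It has finite length, and hence is semisimple. But $J(\phi_1)$ is the only irreducible subrepresentation of $I(\phi_1,-1/2)$. Thus $\HH_\omega$ is the completion of $J(\phi_1)$, and Theorem \ref{even} follows. \qed

\section{Proof of Theorem \ref{odd}}
We have $L^2(H\bs G)=\Ind_{G'}^GL^2(H\bs G')$. In view of Theorem \ref{even}, the essential point is the following.

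\begin{prop}\label{induce}
Suppose that $\phi_1\in\Phi_n$ is multiplicity-free and that $J(\phi_1)$ is unitarizable. Then the unitary induction of $J(\phi_1)$ decomposes as
\[
\Ind_{G'}^GJ(\phi_1)\cong\int^\oplus_{\Phi_{n+1}}\pi(\phi_1\oplus\phi_2)\,d\phi_2.
\]
\end{prop}

We fix such a $\phi_1$, and let $\tau$ and $\ell$ be as in \S\ref{zeta}.

\subsection{Transfer to the Whittaker space}
Let $\II_s$ be the smooth compact induction of $I(\phi_1,s)$ from $G'$ to $G$. Its elements are functions $\FF\colon G\rightarrow I(\phi_1,s)$. Put
\[
T\FF(g)=\int_{U\bs U_G}\ell(\FF(ug)(1))\psi(u)^{-1}du.
\]
The integrand has compact support, as the $U_G$-orbits in $G'\bs G$ are closed. Thus $T$ is a $G$-map from $\II_s$ to $C^\infty(N\bs G,\psi)$.

\begin{lem}\label{transfer}
Let $s>-1/2$ and $\FF\in\II_s$.
\begin{enumerate}
\item The function $\xi=T\FF$ is square-integrable. The integral \eqref{fourier} converges absolutely, and
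\[
(\widehat{T\FF}(\phi),v)=\int_{G'\bs G}Z(\FF(g),\pi(\phi)(g)v)\,dg.
\]
\item The space $T(\II_s)$ contains $C_c^\infty(N\bs G,\psi)$.
\item If $|s|<1/2$ and $\FF'\in\II_{-s}$, then
\[
\int_{G'\bs G}\pair{\FF'(g),\FF(g)}\,dg=(T\FF',T\FF)=\int_{\Phi_{2n+1}}(\widehat{T\FF'}(\phi),\widehat{T\FF}(\phi))\,d\mu(\phi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For a row vector $y\in E^n$, put
\[
\Theta_g(y)=\int_{U\bs U_G}\FF(ug)(1)\,\psi_E(-y\,x(u))\,du.
\]
This is a locally constant, compactly supported function of $y$ with values in $\tau$. Let $y_m$ be the last row of $m\in M$. A change of variables gives
\begin{equation}\label{explicit}
T\FF(mg)=|\det m|^{(n+1)/2}\,|\det m|^{s+1/2}\,\ell(\tau(m)\Theta_g(y_m)).
\end{equation}
The modulus of $m$ on $U_G$ is $|\det m|^{n+1}$, and $MU_G\bs G$ is compact. So the estimate for Whittaker functions of $\tau$ shows that $T\FF$ is square-integrable for $s>-1/2$.

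Next, consider the integral of $\ell(\FF(g)(1))\overline{W_v(g)}$ over $N'\bs G$. It converges absolutely, by the convergence of $Z$ and because $\FF$ has compact support modulo $G'$. Integrating first over $N'\bs G'$, or first over $N'\bs N=U\bs U_G$, we obtain the formula in (1).

As a function of $g$, the datum $\Theta_g$ is an arbitrary vector in the representation of $G$ induced from the representation of $MU_G$ on $C_c^\infty(E^n,\tau)$. The subspace $C_c^\infty(E^n\setminus\{0\},\tau)$ is compactly induced from $P_nU_G$. By the theorem of Gelfand and Kazhdan \cite{GK}, the functions $p\mapsto\ell(\tau(p)y')$ on $P_n$, for $y'\in\tau$, include all of $C_c^\infty(N_M\bs P_n,\psi)$. Now (2) follows from \eqref{explicit} by induction in stages.

For (3), define $\Theta'_g$ from $\FF'$ in the same way. By \eqref{explicit} and \eqref{kirillov},
\begin{align*}
\int_{N_M\bs M}T\FF'(mg)\overline{T\FF(mg)}\,|\det m|^{-n-1}dm
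&=\int_{P_n\bs M}(\Theta'_g(y_m),\Theta_g(y_m))\,|\det m|\,dm\\
&=\int_{E^n}(\Theta'_g(y),\Theta_g(y))\,dy\\
&=\int_{U\bs U_G}(\FF'(ug)(1),\FF(ug)(1))\,du.
\end{align*}
Integration over $MU_G\bs G$ gives the first equality. For the second, cut off $T\FF$ and $T\FF'$ by an increasing sequence of compact open subsets of $N\bs G$, and apply Theorem \ref{whittaker}. The cut-off functions converge in $L^2$, and their transforms converge pointwise by the absolute convergence in (1).
\end{proof}

For $f\in C_c^\infty(G)$ and a vector $h$ in the compact picture of $I(\phi_1,s)$, put
\[
\FF_s(g)=\int_{G'}f(g'g)\,I(\phi_1,s)(g')^{-1}h\,dg'.
\]
We call a finite sum of such functions a \emph{standard family}. Every element of $\II_{1/2}$ belongs to one. A standard family is fixed by a compact open subgroup independent of $s$. By Lemma \ref{transfer} (1) and the uniform convergence in \S\ref{zeta}, the function $\|\widehat{T\FF_s}(\phi_x)\|^2$ is continuous in $(s,x)$ for $s>-1/2$. It vanishes outside finitely many tori.

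The quantity
\[
B_s(\FF_s)=\int_{G'\bs G}\pair{M(s)\FF_s(g),\FF_s(g)}\,dg
\]
is continuous for $s>0$. By Lemma \ref{transfer} and Theorem \ref{FE}, we have
\begin{equation}\label{Bs}
B_s(\FF_s)=\int_{\Phi_{2n+1}}c(s,\phi)\,\|\widehat{T\FF_s}(\phi)\|^2\,d\mu(\phi),\qquad 0<s<1/2.
\end{equation}

\subsection{The limit measure}\label{limit}
Since $\phi_1$ is multiplicity-free, we can write
\[
\phi_1=\rho_1\oplus\dots\oplus\rho_{r_1}\oplus\bigoplus_{j=1}^{r_2}(\eta_j\oplus\eta_j^*).
\]
Here all summands are irreducible and distinct, and the $\rho_i$ are conjugate-orthogonal. Put $r=r_1+r_2$ and $\ep=1/2-s$. By \eqref{asai}, the factor $L(z,\As^+(\phi_1)^\vee)$ has a pole of order $r$ at $z=0$. Hence
\begin{equation}\label{c}
c(s,\phi)=u(\ep,\phi)\,\ep^rL(\ep,\phi\otimes\phi_1^\vee),
\end{equation}
where $u(\ep,\phi_x)$ is continuous and nowhere zero on $[0,1/4]\times\T$ for each torus $\T$.

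The representation $\phi\otimes\phi_1^\vee$ is tempered and conjugate self-dual, so its $L$-factor is real for $\ep>0$. This factor has no zeros or poles there and tends to $1$ as $\ep\to\infty$, so it is positive. We therefore have positive measures
\[
d\nu_\ep(\phi)=\ep^rL(\ep,\phi\otimes\phi_1^\vee)\,d\mu(\phi).
\]

\begin{lem}\label{concentrate}
As $\ep\to0$, the measures $\nu_\ep$ converge weakly on each torus. The resulting measure $\nu$ on $\Phi_{2n+1}$ is equivalent to the image of $d\phi_2$ under the map $\phi_2\mapsto\phi_1\oplus\phi_2$ from $\Phi_{n+1}$.
\end{lem}

\begin{proof}
By a partition of unity, we may work near a point of $\T$, which we take to be $x=0$ in \eqref{family}. Replacing $(\delta_i,x_i)$ by $(\delta_i^*,-x_i)$ if necessary, we may assume that no $\delta_i$ is isomorphic to an $\eta_j^*$.

Let $\Sigma=\{\rho_1,\dots,\rho_{r_1},\eta_1,\dots,\eta_{r_2}\}$. For $\alpha\in\Sigma$, let $I_\alpha$ be the set of indices $i$ with $\delta_i\cong\alpha$, and let $m_\alpha\in\{0,1\}$ be the multiplicity of $\alpha$ in $\phi_0$. Note that $m_\alpha=0$ if $\alpha$ is one of the $\eta_j$. We write $\sim$ for equality up to a positive continuous function of $(\ep,x)$ near $(0,0)$. The facts in \S\ref{param} give
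\[
L(\ep,\phi_x\otimes\phi_1^\vee)\sim\prod_{\alpha\in\Sigma}\ep^{-m_\alpha}\prod_{i\in I_\alpha}\frac1{\ep^2+x_i^2},
\qquad
|\gamma^*(\phi_x)|\sim\Delta'\prod_{\alpha\in\Sigma}\Delta_\alpha.
\]
Here $\Delta'$ is a non-zero, non-negative polynomial in the variables which belong to no $I_\alpha$, and
\[
\Delta_\alpha=
\begin{cases}
\prod_{i<j}(x_i^2-x_j^2)^2\prod_ix_i^{2m_\alpha}&\text{if $\alpha$ is conjugate-orthogonal},\\
\prod_{i<j}(x_i-x_j)^2&\text{otherwise},
\end{cases}
\]
with indices in $I_\alpha$. For the last formula we used \eqref{asai}, together with the fact that $L(z,\As^-(\alpha))$ has no pole at $z=0$ for $\alpha\in\Sigma$.

Up to such a positive function, $\nu_\ep$ is thus the product of a measure independent of $\ep$ and of the measures
\[
\nu_{\alpha,\ep}=\ep^{1-m_\alpha}\,\Delta_\alpha\prod_{i\in I_\alpha}\frac{dx_i}{\ep^2+x_i^2},\qquad\alpha\in\Sigma.
\]
There are three cases.
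\begin{enumerate}
\item If $m_\alpha=1$, then $\nu_{\alpha,\ep}$ tends to $\prod_{i<j}(x_i^2-x_j^2)^2\prod_idx_i$ by dominated convergence.
\item If $m_\alpha=0$ and $I_\alpha$ is empty, then $\nu_{\alpha,\ep}$ is the scalar $\ep$, which tends to zero.
\item If $m_\alpha=0$ and $I_\alpha$ is not empty, we divide the domain according to the index $j\in I_\alpha$ for which $|x_j|$ is smallest. On the $j$-th region we have $(x_i-x_j)^2\leq4x_i^2$, so $\Delta_\alpha\prod_{i\neq j}(\ep^2+x_i^2)^{-1}$ is bounded. Substitute $x_j=\ep y$, so that $\ep\,dx_j/(\ep^2+x_j^2)=dy/(1+y^2)$. By dominated convergence, the contribution of this region tends to a positive multiple of the measure
\[
\Delta_\alpha|_{x_j=0}\prod_{i\neq j}x_i^{-2}dx_i
\]
on the hyperplane $x_j=0$. Its density is a non-zero polynomial.
\end{enumerate}

This proves the convergence. Case (2) occurs for some $\alpha$ exactly when the parameter at $x=0$ does not contain $\phi_1$, and then the limit vanishes near this point.

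Otherwise the limit is a finite sum of measures. Each is equivalent to Lebesgue measure on a subspace obtained by choosing one $j\in I_\alpha$ for every $\alpha$ with $m_\alpha=0$, and setting these $x_j$ equal to zero. On such a subspace we have $\phi_x=\phi_1\oplus\phi_{2,x}$, where $\phi_{2,x}$ is a family of the form \eqref{family} in the remaining variables. Its discrete part is obtained from $\phi_0$ by deleting the $\rho_i$ which occur in $\phi_0$ and adding those which do not.

Conversely, start from a family \eqref{family} in $\Phi_{n+1}$ and add $\phi_1$. We obtain a subspace of this kind in a torus of $\Phi_{2n+1}$. The variables set equal to zero correspond to the pairs $\eta_j\oplus\eta_j^*$ and to the $\rho_i$ which now occur twice in the discrete part. So the limit has the asserted class.
\end{proof}

\subsection{Proof}
We first prove Proposition \ref{induce}. Let $s$ tend to $1/2$ in \eqref{Bs}. Only finitely many tori contribute. On each of them, $u(\ep,\phi_x)\|\widehat{T\FF_s}(\phi_x)\|^2$ converges uniformly. By \eqref{c} and Lemma \ref{concentrate}, we obtain
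\begin{equation}\label{final}
B_{1/2}(\FF)=\int_{\Phi_{2n+1}}u(0,\phi)\,\|\widehat{T\FF}(\phi)\|^2\,d\nu(\phi),\qquad\FF\in\II_{1/2}.
\end{equation}
The form $\pair{M(1/2)h,h'}$ on $I(\phi_1,1/2)$ descends to a non-zero invariant sesquilinear form on $J(\phi_1)$. Multiplying $M(s)$ by a constant, we may assume that it is the inner product of $J(\phi_1)$. Then $B_{1/2}\geq0$, and the separated completion of $\II_{1/2}$ for $B_{1/2}$ is $\Ind_{G'}^GJ(\phi_1)$.

Put
\[
\HH=\int^\oplus\pi(\phi)\,|u(0,\phi)|\,d\nu(\phi).
\]
The $\pi(\phi)$ are irreducible and pairwise inequivalent, and $G$ is of type I. So every closed invariant subspace of $\HH$ is the integral over a measurable set of parameters (\cite[\S 8.6]{Di}). By Lemma \ref{transfer} (2), for each $\phi$ there is an $\FF\in\II_{1/2}$ with $\widehat{T\FF}(\phi)\neq0$. Since $\II_{1/2}$ has countable dimension, the vectors $\widehat{T\FF}$ form a dense subspace of $\HH$.

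By \eqref{final}, multiplication by $u(0,\phi)/|u(0,\phi)|$ is a non-negative operator on this subspace, and hence on $\HH$. So $u(0,\phi)>0$ for $\nu$-almost all $\phi$, and \eqref{final} says that $\FF\mapsto\widehat{T\FF}$ extends to an isomorphism $\Ind_{G'}^GJ(\phi_1)\cong\HH$. Lemma \ref{concentrate} identifies the class of the measure. This proves Proposition \ref{induce}.

Next, we prove Theorem \ref{odd}. Unitary induction commutes with direct integrals, so Theorem \ref{even} gives
\[
L^2(H\bs G)\cong\int^\oplus_{\Phi_n}\Ind_{G'}^GJ(\phi_1)\,d\phi_1.
\]
Almost every $\phi_1$ is multiplicity-free, and $J(\phi_1)$ is unitarizable for almost every $\phi_1$ by Theorem \ref{even}. Hence Proposition \ref{induce} applies to almost every fiber. Direct integrals over a standard measure space are isomorphic if their fibers are isomorphic almost everywhere (\cite[\S 8.2]{Di}). Theorem \ref{odd} follows.

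Finally, we prove Corollary \ref{mult}. The atoms of $d\phi_1\,d\phi_2$ are the pairs of discrete parameters, and the map $(\phi_1,\phi_2)\mapsto\phi_1\oplus\phi_2$ has finite fibers. This gives (1).

Let $\pi$ be supercuspidal, and let $m(\pi)$ be the finite multiplicity in (1). The center of $G$ is compact. So the $\pi$-isotypic part of $C_c^\infty(H\bs G)$ is a semisimple direct summand, and it is dense in the $\pi$-isotypic part of $L^2(H\bs G)$. It therefore consists of $m(\pi)$ copies of $\pi$. By Frobenius reciprocity,
\[
\dim\Hom_H(\pi^\vee,\C)=\dim\Hom_G(C_c^\infty(H\bs G),\pi)=m(\pi).
\]
Since $\pi^\vee$ is the complex conjugate of $\pi$, the same holds for $\Hom_H(\pi,\C)$. The parameter $\phi$ of $\pi$ is discrete, so each of its $n$-dimensional subrepresentations is discrete and has a unique complement, which is again discrete. This gives (2). \qed

\subsection{Remark}
The multiplicity in Corollary \ref{mult} (1) is at most $\binom{2n+1}{n}$, with equality when $\phi$ is a sum of distinct conjugate-orthogonal characters. If $\phi_1$ and $\phi_2$ are discrete but share a summand, then $\pi(\phi_1\oplus\phi_2)$ occurs discretely in $L^2(H\bs G)$, although it is not square-integrable on $G$. These representations come from case (3) in \S\ref{limit}.

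The pair of $A$-parameters $(\phi_1\oplus\phi_2,\ \phi_1\boxtimes S_2)$ is relevant in the sense of Gan, Gross and Prasad \cite{GGP2}, and Proposition \ref{induce} is an $L^2$-counterpart of their non-tempered branching law for this pair. It describes only the representations which contribute to the unitary induction. It does not exclude other representations of $G$ which have $J(\phi_1)$ as a smooth quotient.

\end{document}
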